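\documentclass[reqno]{amsart}
\usepackage{amsfonts, amsmath, amsthm, amssymb, geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathcal K}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Keller--Segel blow-up and Hermite polynomials]{Blow-up of one-dimensional logarithmic Keller--Segel equations and zeros of Hermite polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify all finite-time singularities of nonnegative integrable solutions of the Keller--Segel equation
$$\partial_t\rho=\partial_x^2\rho+\partial_x\Bigl(\rho\,\Bigl(2\,\mathrm{p.v.}\!\int_\R\frac{\rho(y,t)}{x-y}\,dy+b\Bigr)\Bigr)$$
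on $\R$, where $b$ is any bounded drift which is uniformly H\"older continuous in $x$. The critical mass is $1$. Every blow-up point $a$ receives an integer mass $n$. This mass is carried by $n$ Cauchy densities, whose centers are asymptotically the zeros of the $n$-th Hermite polynomial on the scale $\sqrt{2(T-t)}$. Their common width is $2\pi\rho^*(a)(T-t)$, where $\rho^*$ is the regular part of the final profile, which is continuous and strictly positive. No symmetry, moment or smallness condition is needed.

For $b=0$ we show that all configurations of points and integer masses allowed by the total mass occur, and that a single point of mass $1$ occurs for an open and dense set of initial data of each supercritical mass. We also determine the rate of the infinite-time concentration at the critical mass.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{CPS}, Calvez, Perthame and Sharifi Tabar studied a modified Keller--Segel system in which the interaction kernel is logarithmic in every dimension. On the real line, and with an additional drift $b=b(x,t)$, this is the equation
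\begin{equation}\label{KS}
\partial_t\rho=\partial_x^2\rho+\partial_x\bigl(\rho\,(2\K\rho+b)\bigr),\qquad \K\rho(x):=\mathrm{p.v.}\!\int_\R\frac{\rho(y)}{x-y}\,dy,
\end{equation}
for a density $\rho\ge0$ with conserved mass $M=\int\rho\,dx$. For $b=0$ it has the same mass-critical scaling and the same gradient flow structure as the planar parabolic-elliptic Keller--Segel system, for which it serves as a one-dimensional model. The critical mass is $M=1$, and the Cauchy densities
$$Q_\lambda(x):=\frac{\lambda}{\pi(x^2+\lambda^2)}\qquad(\lambda>0)$$
are stationary. Solutions with $M<1$ are global and spread in a self-similar way, while solutions with $M>1$ and finite second moment break down in finite time; see \cite{CPS, BCC, CC} for precise statements.

The second moment argument does not say how much mass enters a singularity, at which rate, or with which profile. In the plane, the question whether a singularity contains exactly the critical mass goes back to Childress and Percus \cite{CP}. There, precise blow-up solutions were constructed in \cite{HV, RS}, radial solutions were classified in \cite{Mi, BC1}, and a collision of two bubbles was constructed in \cite{CGMN}. In general the singular masses are expected to be integer multiples of the critical one; see the discussion in \cite{CS}. In dimension one, Calvez and Gallou\"et \cite{CG} posed the mass quantization problem for a particle approximation of \eqref{KS}, and they proved stability and rigidity results for this approximation. To our knowledge, the questions of mass, rate and profile have remained open for the equation \eqref{KS} itself, even for $b=0$.

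In this paper we answer these three questions for all solutions of \eqref{KS}. We assume that $b$ is real-valued and measurable, and that for some $\alpha\in(0,1)$ and $B<\infty$,
\begin{equation}\label{drift}
|b(x,t)|\le B,\qquad |b(x,t)-b(y,t)|\le B|x-y|^\alpha\qquad(x,y\in\R,\ 0<t<T).
\end{equation}
The drift may depend on the solution. Thus all equations $\partial_t\rho=\partial_x^2\rho+\partial_x(\rho\,(W'*\rho+V'))$ are covered for which $W'(x)-2/x$ and $V'$ are bounded and uniformly H\"older continuous. An example is the Bessel kernel $W(x)=-2K_0(\mu|x|)$, $\mu>0$, of an attractant which diffuses and decays in the plane.

By a \emph{solution on $[0,T)$} we mean a nonnegative, nonzero function $\rho\in C([0,T);L^1(\R))$ which is bounded on $\R\times[t_1,t_2]$ for all $0<t_1<t_2<T$ and satisfies \eqref{KS} in the sense of distributions. We shall see that $\rho$ is then continuous for $t>0$. It \emph{blows up at $T$} if $T<\infty$ and $\limsup_{t\uparrow T}\|\rho(\cdot,t)\|_\infty=\infty$. Let $h_{n,1}<\dots<h_{n,n}$ be the zeros of the $n$-th Hermite polynomial for the weight $e^{-x^2/2}$. Our main result, which is proved in Sections \ref{sec-linear} and \ref{sec-profile}, is the following.

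\begin{theorem}\label{thm-main}
Let $b$ satisfy \eqref{drift}, and let $\rho$ be a solution of \eqref{KS} with mass $M$ which blows up at $T$. Then there are $k\ge1$ points $a_1<\dots<a_k$, integers $n_1,\dots,n_k\ge1$, a continuous and strictly positive function $\rho^*\in L^1(\R)$, and centers
\begin{equation}\label{centers}
x_{l,j}(t)=a_l+\sqrt{2(T-t)}\;h_{n_l,j}+O\bigl((T-t)^{3/4}\bigr)\qquad(l=1,\dots,k,\ j=1,\dots,n_l)
\end{equation}
such that the following holds with the widths
\begin{equation}\label{width}
\lambda_l(t):=2\pi\rho^*(a_l)\,(T-t).
\end{equation}
\begin{enumerate}
\item[\rm(1)] For each $l$, as $r:=|x-a_l|+\sqrt{T-t}\to0$ with $t<T$,
\begin{equation}\label{profile}
\rho(x,t)=\bigl(1+O(r^{1/2})\bigr)\Bigl(\rho^*(a_l)+\sum_{j=1}^{n_l}Q_{\lambda_l(t)}\bigl(x-x_{l,j}(t)\bigr)\Bigr).
\end{equation}
\item[\rm(2)] For $t\uparrow T$, we have $\rho(\cdot,t)\to\rho^*$ locally uniformly on $\R\setminus\{a_1,\dots,a_k\}$, and
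$$\rho(\cdot,t)-\sum_{l=1}^k\sum_{j=1}^{n_l}Q_{\lambda_l(t)}\bigl(\cdot-x_{l,j}(t)\bigr)\longrightarrow\rho^*\quad\text{in }L^1(\R).$$
In particular, $\rho(\cdot,t)\to\rho^*+\sum_l n_l\delta_{a_l}$ weakly, and $n_1+\dots+n_k<M$.
\item[\rm(3)] $\displaystyle\lim_{t\uparrow T}\,(T-t)\,\|\rho(\cdot,t)\|_\infty=\max_l\frac1{2\pi^2\rho^*(a_l)}$.
\end{enumerate}
\end{theorem}

As the self-similar rate would be $\|\rho(\cdot,t)\|_\infty\asymp(T-t)^{-1/2}$, every blow-up is of type II. The exponent is always the same, and there is no logarithmic correction as in the plane.

For $b=0$, the inequality $\sum_ln_l<M$ is the only restriction on the singular part. Hence a singularity need not contain exactly the critical mass. It does so, however, for generic data. To state this, let $X_M$ be the set of all nonnegative $\rho_0\in L^1(\R)$ with mass $M$, equipped with the $L^1$-distance. In Section \ref{sec-patterns} we show:

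\begin{theorem}\label{thm-patterns}
Let $b=0$ and $M>1$.
\begin{enumerate}
\item[\rm(1)] For each initial value $\rho_0\in X_M$, the maximal solution blows up in finite time.
\item[\rm(2)] For all $k\ge1$, all $a_1<\dots<a_k$, and all positive integers $n_1,\dots,n_k$ with $\sum_ln_l<M$, there is a positive rational function $\rho_0\in X_M$ for which Theorem \ref{thm-main} holds with exactly these points and integers.
\item[\rm(3)] The set of all $\rho_0\in X_M$ with $k=1$ and $n_1=1$ is open and dense in $X_M$.
\end{enumerate}
\end{theorem}

Part (1) is a routine localization of the second moment argument, which we need for part (3). For $M=1$, Theorem \ref{thm-main}(2) excludes blow-up in finite time. In Section \ref{sec-critical} we obtain the following counterpart of a recent planar result of Buseghin and Collot \cite{BC2}.

\begin{theorem}\label{thm-critical}
Let $b=0$, and let $\rho_0\in X_1$ have mean $\bar x$ and variance $\sigma^2<\infty$. Then
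$$\lim_{t\to\infty}\bigl\|\rho(\cdot,t)-Q_{\lambda(t)}(\cdot-\bar x)\bigr\|_{L^1}=0\qquad\text{with}\qquad\lambda(t):=\frac{\sqrt\pi\,\sigma^2}{4\sqrt t}.$$
\end{theorem}

The proofs are based on the function $\exp\int\log(z-y)\rho(y,t)\,dy$. For a sum of unit point masses it is the polynomial $\prod_j(z-x_j(t))$, and the relation between the heat equation and the motion of its zeros is classical \cite{Ca}. For $b=0$, passing to this function is the Hopf--Cole transformation of a complex Burgers equation. The reduction of equations of type \eqref{KS} with $b=0$ to the Burgers equation and its use for explicit solutions are known; see Matsuno \cite{Ma} and \cite{BLM, CaC}. Pol\'a\v cik and \v Sver\'ak \cite{PS} studied singularities of the complex Burgers equation as zeros of complex caloric functions, and they used heat polynomials to show that these zeros are isolated.

Two further ingredients lead to Theorem \ref{thm-main}. First, the linearization survives the drift $b$, although the equation is then no longer explicitly solvable. The drift produces a commutator which acts as a real potential and is controlled by the mass alone. This gives a linear parabolic equation with real coefficients which remain under control up to time $T$. Second, the condition $\rho\ge0$ is a sign condition on the Wronskian of two real solutions of this equation. It forces their orders of vanishing to be consecutive integers $n$ and $n+1$, and this fixes the rate. The expansion by heat polynomials which we need here is proved in an appendix in Section \ref{sec-appendix}. The method is one-dimensional, and we make no claim about the planar system.

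\section{A linear parabolic equation for the logarithmic potential}\label{sec-linear}

In this section, $\rho$ is a solution on $[0,T)$ with $T<\infty$, and $b$ satisfies \eqref{drift}. For $t>0$ we have $\rho\in L^2$ and thus $\rho\,\K\rho\in L^1$. A cutoff and a symmetrization therefore give
\begin{equation}\label{weak}
\frac{d}{dt}\int\chi\rho\,dx=\int(\chi''-b\chi')\rho\,dx-\iint\frac{\chi'(x)-\chi'(y)}{x-y}\,\rho(x,t)\rho(y,t)\,dx\,dy
\end{equation}
in integrated form for all smooth $\chi$ for which $\chi,\chi',\chi''$ are bounded. In particular, the mass $M$ is constant. Applying \eqref{weak} to $\chi(\cdot/R)$, where $\chi$ vanishes near $0$ and equals $1$ outside $[-1,1]$, we get
\begin{equation}\label{tight}
\lim_{R\to\infty}\ \sup_{0\le t<T}\int_{|x|\ge R}\rho(x,t)\,dx=0.
\end{equation}

Fix $a\in\R$ and put $\ell(y):=\frac12\log(1+(y-a)^2)$. For $\Im z\ge0$ and $0<t<T$ we define
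\begin{equation}\label{phi}
\varphi(z,t):=\exp\int_\R\bigl(\log(z-y)-\ell(y)\bigr)\rho(y,t)\,dy,
\end{equation}
where $\arg(z-y)\in[0,\pi]$. This function is continuous and has no zeros. A change of $a$ multiplies it by a positive function of $t$ which is bounded from above and away from $0$. For $\Im z>0$, the quotient $\varphi_z/\varphi$ is the Cauchy transform $G(z,t):=\int\rho(y,t)(z-y)^{-1}dy$. Its $L^2$-boundary values are
\begin{equation}\label{plemelj}
\frac{\varphi_x}{\varphi}=\K\rho-i\pi\rho\qquad\text{on }\R.
\end{equation}

We begin with two bounds which only depend on the mass.

\begin{lemma}\label{lem-bounds}
We have $|\varphi(x,t)|\le3^M$ for $|x-a|\le2$. Moreover, for $0<h\le1/2$,
\begin{equation}\label{lower}
\max_{|x-a|\le h}|\varphi(x,t)|\ge3^{-M}(h/4)^{\mu(t)}\qquad\text{with}\qquad\mu(t):=\int_{a-1}^{a+1}\rho(y,t)\,dy\le M.
\end{equation}
\end{lemma}

\begin{proof}
The upper bound follows from $|x-y|\le3e^{\ell(y)}$. The mean value of $\log|x-y|$ over $x\in[a-h,a+h]$ is at least $\log h-1$ for all $y$. Hence, for $|y-a|\le1$, the mean value of $\log|x-y|-\ell(y)$ is at least $\log(h/4)$. For $|y-a|>1$ we have $|x-y|\ge|y-a|/2\ge e^{\ell(y)}/3$ on this interval. The mean value of $\log|\varphi(\cdot,t)|$ is thus at least $\mu(t)\log(h/4)-M\log3$.
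\end{proof}

\begin{lemma}\label{lem-linear}
On $\R\times(0,T)$, the function $\varphi$ belongs to $W^{2,1}_{q,\mathrm{loc}}$ for all $q<\infty$ and solves
\begin{equation}\label{linear}
\varphi_t=\varphi_{xx}+b\,\varphi_x+c\,\varphi
\end{equation}
with a real, locally bounded function $c$. For $p:=(1-\alpha/2)^{-1}>1$,
\begin{equation}\label{c-bound}
\sup_{0<t<T}\|c(\cdot,t)\|_{L^p(a-2,a+2)}\le C(M,B,\alpha).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Im z>0$. We apply \eqref{weak} to the bounded function $\chi(y)=\log(z-y)-\ell(y)$. As
$$\frac1{x-y}\Bigl(\frac1{z-x}-\frac1{z-y}\Bigr)=\frac1{(z-x)(z-y)},$$
we obtain
\begin{equation}\label{log-eq}
\frac{\varphi_t}{\varphi}=G_z+G^2+\int\frac{b(y,t)\rho(y,t)}{z-y}\,dy-\gamma(t).
\end{equation}
Here $\gamma(t)$ is the right-hand side of \eqref{weak} with $\ell$ in place of $\chi$. It is real, and $|\gamma|\le M+BM+M^2$. Since $\varphi_{zz}=(G_z+G^2)\varphi$, the function $\varphi(x+i\varepsilon,t)$ solves \eqref{linear} with the potential
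$$c_\varepsilon(x,t):=\int\frac{b(y,t)-b(x,t)}{x+i\varepsilon-y}\,\rho(y,t)\,dy-\gamma(t).$$
By \eqref{drift}, the quotient in this integral is dominated by $2B\min(|x-y|^{\alpha-1},|x-y|^{-1})$. Hence, for $\varepsilon\downarrow0$, the $c_\varepsilon$ converge pointwise and locally boundedly on $\R\times(0,T)$ to the real function $c:=c_0$. The dominating kernel belongs to $L^p(\R)$, so that Young's inequality yields \eqref{c-bound}.

Furthermore, $\varphi(\cdot+i\varepsilon,t)\to\varphi(\cdot,t)$ locally uniformly, and $G(\cdot+i\varepsilon,t)$ converges in $L^2$, with bounds which are locally uniform in $t$. Thus \eqref{linear} holds in the sense of distributions, and $\varphi_x\in L^2_{\mathrm{loc}}$. The interior $L^q$-estimates for the heat operator and the parabolic Sobolev embedding \cite{LSU} now give $\varphi\in W^{2,1}_{q,\mathrm{loc}}$ successively for $q=2$, $q=6$, and all $q<\infty$.
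\end{proof}

In particular, $\varphi_x$ is continuous, and by \eqref{plemelj} so are $\rho$ and $\K\rho$. We next remove the potential $c$ in a neighborhood of $(a,T)$.

\begin{proposition}\label{prop-F}
There are constants $\delta\in(0,T/2)$ and $C$, independent of $a$, such that on the rectangle $D:=[a-1,a+1]\times[T-\delta,T]$ we can write $\varphi=\omega F$ for $t<T$ with the following properties:
\begin{enumerate}
\item[\rm(1)] $\omega,\omega_x,F,F_x$ are continuous on $D$ and bounded by $C$, and $\omega$ is real with $1/2\le\omega\le3/2$.
\item[\rm(2)] $F\in W^{2,1}_q(D)$ for all $q<\infty$, and
\begin{equation}\label{F-eq}
F_t=F_{xx}+\beta F_x\qquad\text{with a real function }\beta,\quad|\beta|\le B+2.
\end{equation}
\item[\rm(3)] $\pi\rho=-\Im(F_x/F)$ for $t<T$.
\end{enumerate}
\end{proposition}

\begin{proof}
On $\R\times[T-2\delta,T]$ we solve
$$\omega_t=\omega_{xx}+\mathbf 1_{\{|x-a|<2\}}(b\,\omega_x+c\,\omega),\qquad\omega(\cdot,T-2\delta)=1.$$
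For $t\le1$, the heat semigroup maps $L^p(\R)$ into $C^1_b(\R)$ with norm at most $Ct^{-1/2-1/(2p)}$. This is integrable at $0$, because $p>1$. By \eqref{drift} and \eqref{c-bound}, Duhamel's formula therefore defines a contraction on $C([T-2\delta,T];C^1_b(\R))$ for small $\delta$. Its fixed point is real and satisfies $|\omega-1|+|\omega_x|\le1/2$. As $c$ is locally bounded for $t<T$, we have $\omega\in W^{2,1}_{q,\mathrm{loc}}$ there.

By Lemma \ref{lem-linear}, $F:=\varphi/\omega$ solves \eqref{F-eq} with $\beta:=b+2\omega_x/\omega$ for $|x-a|<2$ and $T-2\delta<t<T$. Moreover, $|F|\le2\cdot3^M$ by Lemma \ref{lem-bounds}. The interior $L^q$-estimates for \eqref{F-eq} bound $F$ in $W^{2,1}_q(D\cap\{t<T'\})$ uniformly in $T'<T$. This gives (2) and, by the Sobolev embedding, (1). Part (3) follows from \eqref{plemelj}, as $\omega$ is real.
\end{proof}

Hence $\varphi$ and $\varphi_x$ extend continuously to $\R\times(0,T]$, and the closed set
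$$S:=\{x\in\R:\ \varphi(x,T)=0\}$$
does not depend on $a$. The next lemma describes the solution away from $S$.

\begin{lemma}\label{lem-regular}
The solution $\rho$ extends to a continuous, strictly positive function on $(\R\times(0,T])\setminus(S\times\{T\})$. Moreover, it is bounded on $\{|x|\ge R\}\times[T-\delta,T)$ for some $R$.
\end{lemma}

\begin{proof}
The continuous extension is given by \eqref{plemelj}. On the same set, $v:=2\K\rho+b=2\Re(\varphi_x/\varphi)+b$ is locally bounded, and $\rho$ is a nonnegative weak solution of the linear equation $\rho_t=(\rho_x+v\rho)_x$. By the parabolic Harnack inequality \cite{AS}, the supremum of such a solution over a cylinder is bounded by a constant times its infimum over a later cylinder. As $M>0$, this gives first $\rho>0$ for $0<t<T$, and then $\rho(x,T)>0$ for $x\notin S$.

If $|a|$ is large, then $\mu(t)\le1/2$ for all $t$ by \eqref{tight}. For $t\in[T-\delta,T)$, inequality \eqref{lower} and the bound $|\varphi_x|\le C$ on $D$ then imply
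$$|\varphi(a,t)|\ge3^{-M}\sqrt h/2-Ch .$$
For a small fixed $h$, this is a positive constant which is independent of $a$. The bound for $\rho(a,t)$ now follows from \eqref{plemelj}.
\end{proof}

We put $\rho^*(x):=\rho(x,T)$ for $x\notin S$. If $\rho$ blows up at $T$, then $S\ne\emptyset$ by Lemma \ref{lem-regular}.

\section{Blow-up profiles and zeros of Hermite polynomials}\label{sec-profile}

In this section we analyze $F$ near a point of $S$ and prove Theorem \ref{thm-main}. After a translation, this point is $a=0$. We write
$$s:=T-t\ge0,\qquad r:=|x|+\sqrt s,$$
and all constants may depend on the solution. Recall the heat polynomials
$$H_n(x,s):=e^{-s\partial_x^2}x^n=\prod_{j=1}^n\bigl(x-\sqrt{2s}\,h_{n,j}\bigr)\qquad(n\ge0).$$
They satisfy $H_n(\theta x,\theta^2s)=\theta^nH_n(x,s)$, and the functions $H_n(x,T-t)$ form a basis of the polynomial solutions of the heat equation. With $H_n':=\partial_xH_n$, the recurrence of the Hermite polynomials reads
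\begin{equation}\label{recurrence}
H_{n+1}=xH_n-2sH_n'.
\end{equation}

We need two facts on real solutions $u$ of \eqref{F-eq} which belong to $W^{2,1}_q(D)$ for all $q<\infty$. The first one is of a well-known type \cite{AV, An, Ch}. We prove it in Section \ref{sec-appendix} in the form used here.

\begin{lemma}\label{lem-expansion}
Either $u=O(r^m)$ for all $m$, or there are an integer $m\ge0$ and a constant $c\ne0$ with
\begin{equation}\label{expansion}
u=cH_m+O(r^{m+1/2}),\qquad u_x=cH_m'+O(r^{m-1/2})\qquad(r\to0).
\end{equation}
\end{lemma}

The second fact is the doubling inequality of Escauriaza, Fern\'andez and Vessella \cite[Theorem 2(1)]{EFV}, which holds for all local solutions of $|u_t-u_{xx}|\le C(|u|+|u_x|)$. After rescaling it gives:

\begin{theorem}[\cite{EFV}]\label{thm-EFV}
If $u(\cdot,T)$ does not vanish identically on any neighborhood of $0$, then there is a constant $C$ with $\int_{-2h}^{2h}u(x,T)^2dx\le C\int_{-h}^{h}u(x,T)^2dx$ for all small $h>0$.
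\end{theorem}

In this situation, iteration shows that $\int_{-h}^hu(x,T)^2dx$ is bounded below by a power of $h$. The second alternative of Lemma \ref{lem-expansion} then holds.

We now use the positivity of $\rho$.

\begin{proposition}\label{prop-orders}
Let $0\in S$. After multiplication of $F$ by a nonzero complex constant, there are an integer $n\ge1$ and a number $\kappa>0$ such that $f:=\Re F$ and $g:=\Im F$ satisfy
\begin{equation}\label{fg}
\begin{aligned}
f&=H_n+O(r^{n+1/2}), & f_x&=H_n'+O(r^{n-1/2}),\\
g&=-\kappa H_{n+1}+O(r^{n+3/2}),\qquad & g_x&=-\kappa H_{n+1}'+O(r^{n+1/2}).
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
As $\beta$ is real, the real and imaginary parts of all multiples of $F$ solve \eqref{F-eq}. Letting $t\uparrow T$ in \eqref{lower}, we see that $\max_{|x|\le h}|F(x,T)|\ge c\,h^M$ with $c>0$. Hence $\Re F$ and $\Im F$ do not both vanish to infinite order. By Lemma \ref{lem-expansion}, $F$ has an expansion \eqref{expansion} with some order $n$ and a nonzero complex coefficient, where $n\ge1$ because $F(0,T)=0$. We divide $F$ by this coefficient. Then the first line of \eqref{fg} holds, and $g=O(r^{n+1/2})$. In particular, $0$ is an isolated point of $S$.

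By Proposition \ref{prop-F}(3), wherever $F\ne0$,
\begin{equation}\label{rho-fg}
\pi\rho=\frac{J}{f^2+g^2}\qquad\text{with}\qquad J:=gf_x-fg_x .
\end{equation}
If $g(\cdot,T)$ vanished near $0$, then $\rho^*(x)=0$ for small $x\neq0$, which contradicts Lemma \ref{lem-regular}. By Theorem \ref{thm-EFV} and Lemma \ref{lem-expansion}, $g$ therefore has an expansion \eqref{expansion} with some order $m\ge n+1$ and some real coefficient $-\kappa\ne0$. It follows that
\begin{equation}\label{J}
J=\kappa\,(H_nH_m'-H_mH_n')+O(r^{n+m-1/2}).
\end{equation}
The main term is parabolically homogeneous of degree $n+m-1$. As $J\ge0$, it is nonnegative for all $x\in\R$ and $s\ge0$.

Take $s=1$, and let $\nu$ be the number of common zeros of $H_n$ and $H_m$. The nonconstant rational function $H_m/H_n$ has $m-\nu$ distinct real zeros and $n-\nu$ poles. Its derivative does not change sign. It thus has at most one zero in each of the $n-\nu+1$ intervals into which the poles divide $\R$. Hence $m=n+1$. Finally, for $s=0$ the main term in \eqref{J} is $\kappa x^{2n}$, so that $\kappa>0$.
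\end{proof}

The sign property of Wronskians used in the last paragraph is the simplest case of the Krein--Adler criterion; see \cite{Ad}.

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $0\in S$, and let $f,g,n,\kappa$ be as in Proposition \ref{prop-orders}. Put
$$\xi_j:=\sqrt{2s}\,h_{n,j},\qquad\lambda:=2\kappa s.$$
In the first three steps, $s>0$ and $r$ is small.

\emph{Step 1: The zeros of $f$.} Fix $\eta>0$ so small that the intervals $I_j:=\{|x-\xi_j|\le\eta\sqrt s\}$ are disjoint and contain no zero of $H_n'$. By homogeneity, $r\asymp\sqrt s$ and $|H_n'|\asymp r^{n-1}$ on $I_j$, while $|H_n|\asymp r^n$ outside these intervals. By \eqref{fg}, $f(\cdot,t)$ thus has exactly one zero $x_j=x_j(t)$ in $I_j$, and $x_j=\xi_j+O(s^{3/4})$. This is \eqref{centers}. Let
$$P:=\prod_{j=1}^n(x-x_j),\qquad d:=\min_j|x-x_j|=|x-x_*|,$$
where $x_*$ is a zero nearest to $x$. For all other zeros, $|x-x_j|\asymp r$. Therefore,
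\begin{equation}\label{P}
P=H_n+O(r^{n+1/2}),\qquad P_x=H_n'+O(r^{n-1/2}),\qquad|P|\asymp d\,r^{n-1}.
\end{equation}
We may assume that $d>0$, as the final estimate extends to $d=0$ by continuity. We claim that
\begin{equation}\label{f-P}
f/P=1+O(r^{1/2}).
\end{equation}
Outside the intervals $I_j$, this follows directly from \eqref{fg} and \eqref{P}. On $I_j$, both $f$ and $P$ vanish at $x_j$, and $f_x/P_x=1+O(s^{1/4})$. There, Cauchy's mean value theorem gives \eqref{f-P}.

\emph{Step 2: Numerator and denominator in \eqref{rho-fg}.} By \eqref{recurrence}, $H_{n+1}/H_n=x-2s\sum_j(x-\xi_j)^{-1}$. Differentiation gives
$$H_nH_{n+1}'-H_{n+1}H_n'=\prod_j(x-\xi_j)^2+2s\sum_j\prod_{l:\,l\ne j}(x-\xi_l)^2\asymp r^{2n}.$$
Replacing all $\xi_j$ by $x_j$ changes this expression by $O(r^{2n+1/2})$. Hence, by \eqref{J} with $m=n+1$,
\begin{equation}\label{numerator}
\frac J{P^2}=\bigl(1+O(r^{1/2})\bigr)\Bigl(\kappa+\sum_j\frac\lambda{(x-x_j)^2}\Bigr).
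\end{equation}
Next, \eqref{recurrence}, \eqref{fg} and \eqref{P} show that $g=-\kappa xP+\lambda P_x+O(r^{n+3/2})$. Thus
$$\frac gP=\frac\lambda{x-x_*}+O(r)+O\Bigl(\frac{r^{5/2}}d\Bigr).$$
As $r^2\le C(d^2+s)$, both error terms are $O\bigl(r^{1/2}(1+\lambda/d)\bigr)$. Together with \eqref{f-P}, this yields
\begin{equation}\label{denominator}
\frac{f^2+g^2}{P^2}=\bigl(1+O(r^{1/2})\bigr)\Bigl(1+\frac{\lambda^2}{d^2}\Bigr).
\end{equation}

\emph{Step 3: The local profile.} Let $A:=\kappa+\sum_{j:\,x_j\ne x_*}\lambda(x-x_j)^{-2}$. As $(x-x_j)^2\ge cs$ in this sum, $\kappa\le A\le C$. By \eqref{rho-fg}, \eqref{numerator} and \eqref{denominator},
$$\pi\rho=\bigl(1+O(r^{1/2})\bigr)\,\frac{Ad^2+\lambda}{d^2+\lambda^2}.$$
On the other hand,
$$\kappa+\sum_j\frac{\lambda}{(x-x_j)^2+\lambda^2}=\bigl(1+O(s)\bigr)\Bigl(A+\frac\lambda{d^2+\lambda^2}\Bigr)=\bigl(1+O(s)\bigr)\,\frac{Ad^2+\lambda(1+A\lambda)}{d^2+\lambda^2},$$
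where $A\lambda=O(s)$. We conclude that
$$\rho(x,t)=\bigl(1+O(r^{1/2})\bigr)\Bigl(\frac\kappa\pi+\sum_{j=1}^nQ_\lambda(x-x_j)\Bigr).$$
For fixed small $x\ne0$ and $t\uparrow T$, this gives $\rho^*(x)=(1+O(|x|^{1/2}))\,\kappa/\pi$. Hence $\rho^*$ extends continuously to $0$ with $\rho^*(0)=\kappa/\pi>0$, and $\lambda=2\pi\rho^*(0)(T-t)$. This proves \eqref{profile}.

\emph{Step 4: The global statements.} By \eqref{profile}, the mass in each neighborhood of a point of $S$ is at least $1-o(1)$ for $t\uparrow T$. So the nonempty set $S$ is finite, say $S=\{a_1,\dots,a_k\}$. By Lemma \ref{lem-regular} and Step 3, $\rho^*$ is continuous and positive on $\R$. By Fatou's lemma it is integrable.

Consider the difference of the two sides of the $L^1$-limit in (2). For small $\varepsilon>0$, its $L^1$-norm over $\bigcup_l\{|x-a_l|\le\varepsilon\}$ is at most $C\varepsilon^{1/2}+o(1)$ by \eqref{profile}. On compact subsets of $\R\setminus S$ it tends to $0$ uniformly by Lemma \ref{lem-regular}, and its tails are uniformly small by \eqref{tight}. This proves the $L^1$-convergence. It follows that $M=\sum_ln_l+\int\rho^*dx>\sum_ln_l$.

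Finally, by Lemma \ref{lem-regular}, $\rho$ stays bounded outside the $\varepsilon$-neighborhoods of the $a_l$ as $t\uparrow T$. By \eqref{profile}, its maximum over the $l$-th neighborhood is $(1+O(\varepsilon^{1/2})+o(1))/(\pi\lambda_l(t))$. As $\varepsilon$ is arbitrary, (3) follows.
\end{proof}

\section{Existence of all blow-up patterns and the generic case}\label{sec-patterns}

In this section, $b=0$. The local existence theory is standard. As $\|\rho\,\K\rho\|_1\le\pi\|\rho\|_2^2$, Kato's iteration \cite{Ka} in the norm $\sup_t t^{1/4}\|\rho(\cdot,t)\|_2$ yields a solution for each $\rho_0\in X_M$. It is smooth for $t>0$ and can be continued as long as its $L^2$-norm stays bounded. A maximal solution is thus global or blows up.

Let $\Gamma_t(z):=(4\pi t)^{-1/2}e^{-z^2/(4t)}$, and let $\Phi_0$ be any zero-free holomorphic function on the upper half plane for which $\Phi_0'/\Phi_0$ is the Cauchy transform of $\rho_0$. It is a constant multiple of \eqref{phi} at $t=0$, so that $|\Phi_0(z)|\le C(1+|z|)^M$. We define
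\begin{equation}\label{Phi}
\Phi(z,t):=\int_\R\Gamma_t(z-i-x)\,\Phi_0(x+i)\,dx\qquad(z\in\C,\ t>0).
\end{equation}
This function solves the heat equation, is entire in $z$, and is analytic in $t$. By \eqref{log-eq}, $\varphi(z,t)\exp(\int_0^t\gamma)$ also solves the heat equation for $\Im z>0$. By the uniqueness of polynomially bounded solutions on the line $\Im z=1$ and by analytic continuation, it is a constant multiple of $\Phi$ as long as $\rho$ exists. Hence
\begin{equation}\label{rho-Phi}
\pi\rho=-\Im(\Phi_x/\Phi),
\end{equation}
and solutions are unique. Moreover, Sections \ref{sec-linear} and \ref{sec-profile} give the following description.

\begin{lemma}\label{lem-dictionary}
The maximal existence time $T$ is the first positive time at which $\Phi(\cdot,t)$ has a real zero, with $T=\infty$ if there is none. For $T<\infty$, the points $a_l$ are the real zeros of $\Phi(\cdot,T)$, and the $n_l$ are their multiplicities.
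\end{lemma}

For $\Im w<0$ we write $Q^w(x):=Q_{|\Im w|}(x-\Re w)$. The Cauchy transform of $Q^w$ on the upper half plane is $1/(z-w)$.

\begin{proof}[Proof of Theorem \ref{thm-patterns}(1)]
The function $\chi(x):=x^2/(1+x^2)$ increases in $|x|$ and satisfies $|\chi''-2|\le C\chi$. The difference quotient in \eqref{weak} thus differs from $2$ by at most $C(\chi(x)+\chi(y))$. For $e(t):=\int\chi(x/R)\rho(x,t)\,dx$ we obtain
$$R^2e'(t)\le-2M(M-1)+C(1+2M)\,e(t).$$
Choose $R$ so large that $C(1+2M)e(0)<M(M-1)$. Then $e'\le-M(M-1)/R^2$ as long as the solution exists. As $e\ge0$, it is not global.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-patterns}(2)]
Let $N:=\sum_ln_l$, $m:=M-N>0$, and $p(z):=\prod_l(z-a_l)^{n_l}$. For $\Im z\ge-1/2$, consider the solution
$$\psi(z,t):=\int_\R\Gamma_t(u)\,(z+i+u)^m\,du,\qquad\psi(z,0):=(z+i)^m,$$
of the heat equation. On this half plane, $(1+2|u|)^{-1}\le|1+u/(z+i)|\le1+2|u|$. Hence, for each $j\ge0$, the quotient $\partial_z^j\psi/(z+i)^{m-j}$ tends to $m(m-1)\cdots(m-j+1)$ uniformly as $t\to0$. So there is $T_0\in(0,1]$ such that for $0\le t\le T_0$ the function $\psi$ has no zeros there, the quotients $\partial_z^j\psi/\psi$ with $j\le N+1$ are uniformly bounded, and
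\begin{equation}\label{Gl}
G_l(t):=(\psi_z/\psi)(a_l,t)\qquad\text{satisfies}\qquad\Im G_l(t)\le-c<0\qquad(l=1,\dots,k).
\end{equation}
For $0<T\le T_0$, $s=T-t$, and $p_s:=e^{-s\partial_z^2}p$, we define
\begin{equation}\label{Psi}
\Psi(z,t):=p(z-2s\,\partial_z)\,\psi(z,t)=\sum_{j=0}^N\frac{(-2s)^j}{j!}\,p_s^{(j)}(z)\,\partial_z^j\psi(z,t).
\end{equation}
The second equality follows by comparing the powers of $\theta$ in $e^{\theta(z-2s\partial_z)}=e^{\theta z-s\theta^2}e^{-2s\theta\partial_z}$. The operator $z-2(T-t)\partial_z$ commutes with $\partial_t-\partial_z^2$. Thus $\Psi$ solves the heat equation, and $\Psi(\cdot,T)=p\,\psi(\cdot,T)$.

We claim that for small $T$ and $0\le t<T$, the function $\Psi(\cdot,t)$ has no zeros with $\Im z\ge0$. The constants below are uniform in $t\in[0,T_0]$. Let $d:=\min_l|z-a_l|$, so that $|p^{(j)}/p|\le Cd^{-j}$. By \eqref{Psi},
$$\Bigl|\frac{\Psi}{p\,\psi}-1\Bigr|\le C\sum_{j=1}^N\Bigl(\frac{\sqrt s}{d}\Bigr)^j.$$
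Hence all zeros with $\Im z\ge-1/2$ have the form $z=a_l+\sqrt s\,w$ with bounded $w$. The function $E(w,\sqrt s):=s^{-n_l/2}p_s(a_l+\sqrt s\,w)$ is a real polynomial in $w$ and $\sqrt s$, and $E(w,0)$ is a nonzero multiple of $H_{n_l}(w,1)$. For small $s$, its zeros in a large fixed disc are therefore real, simple, and close to those of $H_{n_l}(\cdot,1)$. On this disc, \eqref{Psi} gives
$$s^{-n_l/2}\,\frac\Psi\psi=E(w,\sqrt s)-2\sqrt s\,G_l(t)\,E_w(w,\sqrt s)+O(s).$$
So each zero $w$ differs from a real number by $2\sqrt s\,G_l(t)+O(s)$. By \eqref{Gl}, $\Im w<0$ for small $s>0$. As $s\le T$, the claim follows.

At time $0$ we have $\Psi(z,0)=(z+i)^{m-N}q_T(z)$ with a monic polynomial $q_T$ of degree $2N$, and $q_T\to(z+i)^Np$ as $T\to0$. By the claim, its zeros $w_1,\dots,w_{2N}$ lie in the open lower half plane. Moreover, $N$ of them tend to $-i$. As $Q^w/Q^{-i}\to1$ uniformly on $\R$ for $w\to-i$, the rational function
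$$\rho_0:=(m-N)\,Q^{-i}+\sum_{j=1}^{2N}Q^{w_j}$$
satisfies $\rho_0\ge\frac m2Q^{-i}>0$ for small $T$. Its mass is $m+N=M$, and its Cauchy transform is $\Psi_z(z,0)/\Psi(z,0)$. We can thus take $\Phi=\Psi$, and Lemma \ref{lem-dictionary} completes the proof.
\end{proof}

For part (3) we need a stability result. If $\tilde\rho_0\to\rho_0$ in $X_M$, and if the initial functions are normalized as in \eqref{phi}, then $\tilde\Phi\to\Phi$ locally uniformly on $\C\times(0,\infty)$ with all derivatives, by \eqref{Phi} and dominated convergence.

Assume that $n_1=\dots=n_k=1$ for $\rho_0$. Near $(a_l,T)$, the zeros of $\Phi$ form a curve $z_l(t)$ with $z_l'=-\Phi_{zz}/\Phi_z$. Write $\Phi(z,T)=(z-a_l)Y(z)$. Then $z_l'(T)=-2Y'(a_l)/Y(a_l)$, and \eqref{rho-Phi} gives
\begin{equation}\label{transversal}
\Im z_l'(T)=2\pi\rho^*(a_l)>0.
\end{equation}
By Hurwitz's theorem and the implicit function theorem, there are disjoint neighborhoods $U_l\subset\C\times(0,\infty)$ of the points $(a_l,T)$ with the following property. For all $\tilde\rho_0$ close to $\rho_0$, the zeros of $\tilde\Phi$ in $U_l$ form a single curve $\tilde z_l(t)$ of simple zeros. This curve meets the real axis at exactly one time $\tilde T_l$, and $\tilde T_l\to T$ as $\tilde\rho_0\to\rho_0$.

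\begin{lemma}\label{lem-stable}
In this situation, for all $\tilde\rho_0\in X_M$ close to $\rho_0$, the blow-up time is $\tilde T=\min_l\tilde T_l$. The blow-up points are the points $\tilde z_l(\tilde T)$ with $\tilde T_l=\tilde T$, and each of them has mass $1$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-dictionary}, $\tilde T\le\min_l\tilde T_l$, and it suffices to show that $(\tilde a,\tilde T)\in\bigcup_lU_l$ for each blow-up point $\tilde a$. Assume that this fails along a sequence $\tilde\rho_0\to\rho_0$.

Suppose that the mass of $\tilde\rho_0$ in $[\tilde a-2h,\tilde a+2h]$ is at most $1/2$. Choose a cutoff function $0\le\chi\le1$ with support in this interval, $\chi(\tilde a)=1$, and $|\chi''|\le Ch^{-2}$. By Theorem \ref{thm-main}, $\int\chi\tilde\rho\,dx$ has a limit $\ge1$ at time $\tilde T$. Hence \eqref{weak} gives $\tilde T\ge c(M)h^2$.

The sequence of initial values is uniformly integrable, so that a fixed $h>0$ is admissible, and $\tilde T$ stays away from $0$. It is also tight, so that $h=|\tilde a|/4$ is admissible for large $|\tilde a|$. As $\limsup\tilde T\le T$, the points $\tilde a$ stay bounded. A subsequence of $(\tilde a,\tilde T)$ thus converges to a zero $(a,T')$ of $\Phi$ with $a\in\R$ and $0<T'\le T$. By Lemma \ref{lem-dictionary}, this is one of the points $(a_l,T)$, which is a contradiction.
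\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-patterns}(3)]
Openness is the case $k=1$ of Lemma \ref{lem-stable}. We prove density in two steps.

\emph{Step 1: Removal of multiple zeros.} Let $\rho_0\in X_M$. No function $\Phi(\cdot,t_0)$ with $t_0>0$ vanishes identically, since otherwise $\Phi\equiv0$ by the heat equation and analyticity. Let $z_0\in\C$ be a zero of $\Phi(\cdot,t_0)$ of order $n$. By Taylor's formula and the heat equation,
$$|s|^{-n/2}\,\Phi\bigl(z_0+|s|^{1/2}w,\,t_0-s\bigr)\longrightarrow cH_n(w,\pm1)\qquad(s\to0\pm)$$
locally uniformly in $w$, with $c\ne0$. Both $H_n(w,1)$ and $H_n(w,-1)=i^{-n}H_n(iw,1)$ have $n$ simple zeros. Hence, for small $s\ne0$, the $n$ zeros of $\Phi(\cdot,t_0-s)$ near $z_0$ are simple. The set $\{\Phi=\Phi_z=0\}\subset\C\times(0,\infty)$ is therefore discrete and thus countable.

For $\varepsilon>0$, the initial value $\rho_0*Q_\varepsilon\in X_M$ has the Cauchy transform $G(z+i\varepsilon,0)$, and it corresponds to the function $\Phi(z+i\varepsilon,t)$. For all but countably many $\varepsilon$, this function has no multiple real zeros. As $\rho_0*Q_\varepsilon\to\rho_0$ in $L^1$, we may assume from now on that $n_1=\dots=n_k=1$ and that $\rho_0\ge cQ_1$ for some $c>0$.

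\emph{Step 2: Separation of the blow-up times.} Fix $w$ with $\Im w<0$. For small $\eta\in\C$,
$$\tilde\rho_0:=\rho_0+Q^{w+\eta}-Q^w$$
belongs to $X_M$, and it corresponds to the initial function $\Phi_0(z)\,(1-\eta/(z-w))$. By \eqref{Phi}, \eqref{transversal} and the implicit function theorem,
$$\tilde T_l=T-\Im\bigl(\eta\,\Lambda_l(w)\bigr)+O(|\eta|^2),\qquad\Lambda_l(w):=c_l\int_\R\frac{\Gamma_T(a_l-i-x)\,\Phi_0(x+i)}{x+i-w}\,dx,$$
where $c_l:=\bigl(2\pi\rho^*(a_l)\,\Phi_z(a_l,T)\bigr)^{-1}\ne0$.

Suppose that $\Lambda_l\equiv\Lambda_j$ on the lower half plane for some $l\ne j$. The expansion at $w=-i\infty$ then shows that all moments of
$$\bigl(c_l\,\Gamma_T(a_l-i-x)-c_j\,\Gamma_T(a_j-i-x)\bigr)\,\Phi_0(x+i)$$
vanish. This function has Gaussian decay, so its Fourier transform is entire, and it must be zero. This is impossible, because $\Phi_0$ has no zeros and the two Gaussians are linearly independent.

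As the $\Lambda_l$ are holomorphic, we can choose $w$ such that $\Lambda_1(w),\dots,\Lambda_k(w)$ are distinct. We then let $\eta\to0$ along a ray on which the numbers $\Im(\eta\Lambda_l(w))$ are distinct. For small $\eta\neq0$ on this ray, the times $\tilde T_l$ are distinct. By Lemma \ref{lem-stable}, there is then exactly one blow-up point, and it has mass $1$.
\end{proof}

\section{Concentration in infinite time in the critical case $M=1$}\label{sec-critical}

In this section, $b=0$ and $M=1$. The solution is global by Theorem \ref{thm-main}(2), and \eqref{rho-Phi} holds for all $t>0$. The representation of $\Phi_0$ in the following proof is an instance of the Markov--Krein correspondence; see \cite{Ke}.

\begin{proof}[Proof of Theorem \ref{thm-critical}]
We may assume that $\bar x=0$, and we take $\Phi_0(z)=\exp\int\log(z-y)\rho_0(y)\,dy$. As $M=1$, this function maps the upper half plane into itself. Since $|\log(1+iu)-iu|\le u^2/2$ for real $u$, dominated convergence gives
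$$\Phi_0(z)=z-\frac{\sigma^2}{2z}+o(|z|^{-1})\qquad(z=iy,\ y\to\infty).$$
By Nevanlinna's representation, $\Phi_0(z)=z-\int(z-y)^{-1}d\nu(y)$ with a positive measure $\nu$ of mass $\sigma^2/2$. Let $\mathcal G$ be the Cauchy transform of $\Gamma_1$. The functions $\mathcal G$ and $\mathcal G'$ are bounded and continuous on the closed upper half plane, and $\mathcal G(0)=-i\pi\Gamma_1(0)=-i\sqrt\pi/2$. As the heat semigroup commutes with the Cauchy transform,
$$\Phi(x,t)=x-\frac1{\sqrt t}\int\mathcal G\Bigl(\frac{x-y}{\sqrt t}\Bigr)\,d\nu(y).$$
For $t\to\infty$ we obtain, uniformly in $|x|\le1$, that
$$\Phi(x,t)=x+i\lambda(t)\,(1+o(1)),\qquad\Phi_x(x,t)=1+O(1/t).$$
By \eqref{rho-Phi}, the probability densities $\lambda(t)\rho(\lambda(t)x,t)$ thus converge pointwise to $-\frac1\pi\Im\frac1{x+i}=Q_1(x)$. By Scheff\'e's lemma, they converge in $L^1$.
\end{proof}

\section{Appendix: Expansions by heat polynomials}\label{sec-appendix}

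In this section we prove Lemma \ref{lem-expansion}, with the notation of Section \ref{sec-profile}. It suffices to show the following for all integers $m\ge0$:
\begin{center}
If $u=O(r^{m-1/2})$, then \eqref{expansion} holds with some $c\in\R$, possibly $c=0$.
\end{center}
Indeed, the assumption holds for $m=0$, and if $c=0$, then it holds with $m+1$ in place of $m$.

For $m=0$ the assertion follows from the Sobolev embedding. Let $m\ge1$. The backward parabolic cylinder of radius $r$ at a point with $|x|+\sqrt s=r$ lies in the set where this quantity is at most $4r$. The scaled interior gradient estimate for \eqref{F-eq} thus gives $u_x=O(r^{m-3/2})$. Hence $\zeta:=u_t-u_{xx}=\beta u_x=O(r^{m-3/2})$.

For $j\ge j_0$ with a large $j_0$, let $\zeta_j$ be equal to $\zeta$ on $\{2^{-j-1}<r\le2^{-j}\}$ and $0$ elsewhere, and put
$$w_j(\cdot,t):=\int_{-\infty}^t\Gamma_{t-\tau}*\zeta_j(\cdot,\tau)\,d\tau\qquad(t\le T).$$
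Then $|w_j|\le4^{-j}\|\zeta_j\|_\infty\le C2^{-j(m+1/2)}$ everywhere, and $w_j$ solves the heat equation for $r<2^{-j-1}$. Let $\pi_j$ be its Taylor polynomial at $(0,T)$ of parabolic degree at most $m$, where $t$ has degree $2$. It solves the heat equation as well. By the interior derivative estimates, its coefficients of degree $\nu$ are at most $C2^{-j(m+1/2)}2^{j\nu}$. We use Taylor's formula for $r\le2^{-j-2}$, and the separate bounds for $w_j$ and $\pi_j$ for $r\ge2^{-j-2}$. This gives
$$|w_j-\pi_j|\le C2^{-j(m+1/2)}\min\bigl((2^jr)^{m+1},(2^jr)^m\bigr)=Cr^{m+1/2}\min\bigl((2^jr)^{1/2},(2^jr)^{-1/2}\bigr).$$
The series $w:=\sum_{j\ge j_0}(w_j-\pi_j)$ therefore converges locally uniformly. It satisfies $w=O(r^{m+1/2})$, and $w_t-w_{xx}=\zeta$ for $r<2^{-j_0}$.

Consequently, $u-w$ is a bounded solution of the heat equation for $r<2^{-j_0}$, and it is smooth up to $t=T$. Its Taylor expansion reads $u-w=\sum_{\nu\le m}c_\nu H_\nu+O(r^{m+1})$. As $u-w=O(r^{m-1/2})$, we have $c_\nu=0$ for $\nu<m$. This is the first estimate in \eqref{expansion} with $c=c_m$.

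It follows that $u=O(r^m)$, and thus $u_x=O(r^{m-1})$ as above. The remainder $v:=u-cH_m$ therefore satisfies $v=O(r^{m+1/2})$ and $v_t-v_{xx}=O(r^{m-1})$. The scaled interior gradient estimate for the heat equation now gives $v_x=O(r^{m-1/2})$, which is the second estimate in \eqref{expansion}. \qed

\end{document}
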